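\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,mathrsfs,enumitem,hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
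\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\ww}{\underline{\omega}}
\DeclareMathOperator{\Nr}{N}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Stability of Hecke $L$-values at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K/F$ be a CM extension, $\lambda$ a critical Hecke character of $K$, and $\fl$ a prime of $F$. For every prime $p$ not divisible by $\fl$, ordinary or not, we show that the $p$-adic valuation of the algebraic part of $L(0,\lambda\nu)$ stabilizes as $\nu$ runs through the anticyclotomic characters of $\fl$-power conductor. When $p$ splits completely in $F$ and the weight is small, we compute the stable value at non-ordinary primes. This gives non-vanishing modulo such primes for characters that are not self-dual.
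\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Washington \cite{Wa} proved that Dirichlet $L$-values are $p$-adic units for almost all twists in the cyclotomic $\Z_\ell$-tower, where $\ell\neq p$. One expects the valuations of critical values to stabilize in other $\ell$-adic families of twists as well. For Hecke characters of a CM field and anticyclotomic twists, this is the $p$-stability problem. When $p$ is ordinary it is formulated in \cite[Conjecture 1.3]{He}.

At ordinary primes the problem was first studied by Hida \cite{Hi04}. He wrote the $L$-values as sums of values of an Eisenstein series at CM points, and reduced the question to its $q$-expansion by a density statement for CM points modulo $p$. Hsieh \cite{Hs} and He \cite{He} allowed more general conductors. A gap was later found in the density statement. The repaired version \cite{Hi} yields infinitely many twists where all but finitely many had been claimed; see \cite[\S1.1]{BHTY}. For a different tower over an imaginary quadratic field, again with $p$ split, see \cite{Ta}.

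When the character is self-dual, other methods are available. Finis \cite{Fi} used theta functions, and Burungale, He, Kobayashi and Ota \cite{BHKO} used CM forms on definite quaternion algebras. These works concern imaginary quadratic fields and include non-ordinary primes. The second method was extended to CM fields, for ordinary $p$, by Burungale, He, Tian and Ye \cite{BHTY}, who pose the non-ordinary case as an open problem. Both methods express a central value as the square of a period, and so depend on self-duality.

In this article we remove the ordinary hypothesis without assuming self-duality. Let $F$ be a totally real field, $K/F$ a CM extension, and $\Sigma$ any CM type of $K$. Let $\lambda$ be a Hecke character of $K$ with
\[
\lambda_\infty(z)=\prod_{\sigma\in\Sigma}z_\sigma^{k+\kappa_\sigma}\bar z_\sigma^{-\kappa_\sigma},\qquad k\geq1,\quad\kappa_\sigma\geq0 .
\]
With $\Omega$ the CM period fixed in \S1, we put
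\[
\cL(\lambda)=\frac{\pi^{\kappa}\,\Gamma(k\Sigma+\kappa)}{\Omega^{k\Sigma+2\kappa}}\,L(0,\lambda)\in\bar\Q .
\]
We call $\lambda$ \emph{self-dual} if $\lambda(\varpi_\fq)\Nr\fq=\epsilon_{K/F}(\fq)$ for almost all primes $\fq$ of $F$, and \emph{residually self-dual} if this holds modulo the chosen prime above $p$.

Let $\fl$ be a prime of $F$ above $\ell$. Let $\Gamma\cong\Z_\ell^e$, where $e=[F_\fl:\Q_\ell]$, be the torsion-free quotient of the ring class group of conductor $\fl^\infty$. Its group $\widehat\Gamma$ of finite order characters is a subset of $\mathbf G_m^e$. In Definition \ref{def:type} we attach a sign to all but finitely many $\nu\in\widehat\Gamma$. The sign is always $+$ if $\fl$ splits in $K$, and it records the parity of the conductor if $\fl$ is inert.

\begin{introthm}\label{thm:A}
Let $p\neq\ell$ be any prime. For each sign $\pm$ that occurs there is $\mu^\pm\in\Q\cup\{\infty\}$, which is finite if $\lambda$ is not self-dual, with the following properties.
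\begin{enumerate}
\item $v_p(\cL(\lambda\nu))\geq\mu^\pm$ for all but finitely many $\nu\in\widehat\Gamma$ of sign $\pm$.
\item Equality holds for a Zariski dense set of $\nu$ of sign $\pm$.
\item If $F_\fl=\Q_\ell$, equality holds for all but finitely many $\nu$ of sign $\pm$.
\end{enumerate}
\end{introthm}

Here $p$ may be $2$, may ramify in $F$ or $K$, and may divide the conductor of $\lambda$. If $\fl$ splits in $K$ there is a single constant, and the theorem is the stability statement of \cite[Conjecture 1.3]{He} for $k\geq1$, with no hypothesis on $p$.

Our second result determines the constant. Following \cite{Fi,Hs}, define
\[
\mu_p(\lambda_v)=\inf_{z\in K_v^\times}v_p(\lambda_v(z)-1),\qquad
\mu_p(\lambda)=\sum_v\mu_p(\lambda_v),
\]
where the sum is over the primes $v\neq\fl$ of $F$ that are non-split in $K$ and at which $\lambda$ is ramified. Consider the following conditions.
\begin{enumerate}[label={($p$\arabic*)}]
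\item\label{p1} $p$ splits completely in $F$ and is unramified in $K$, and some prime of $F$ above $p$ is inert in $K$.
\item\label{p2} $\lambda$ is unramified above $p$, $k\leq p-2$, and $k+\kappa_\sigma\leq p$ for all $\sigma$.
\item\label{p3} $\lambda$ is not residually self-dual.
\end{enumerate}

\begin{introthm}\label{thm:B}
Assume \ref{p1}--\ref{p3}. Then $\mu^\pm=\mu_p(\lambda)$. In particular, if $\mu_p(\lambda)=0$ and $F_\fl=\Q_\ell$, then $\cL(\lambda\nu)$ is a $p$-adic unit for all but finitely many $\nu\in\widehat\Gamma$.
\end{introthm}

For example, the theorem applies at any odd supersingular prime of a CM elliptic curve over $\Q$, to any finite order twist of its Hecke character that is unramified at $p$ and not residually self-dual. Outside \ref{p1}--\ref{p3} we do not compute $\mu^\pm$, and for non-split $\fl$ we do not decide whether $\mu^+=\mu^-$.

\subsection*{Outline of the proof}
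The overall strategy is that of Sinnott \cite{Si}, Vatsal \cite{Va} and Hida \cite{Hi04}, and our Eisenstein series is a variant of Hsieh's \cite{Hs}. At a non-ordinary prime the CM points reduce into a proper closed subset of the Hilbert modular variety which does not meet the cusps. Hence they are not dense, and $q$-expansions do not directly detect the values at them. We proceed in three steps.

First, we show that the suitably normalized values reduce to a regular function on an Igusa scheme. This uses the lifting of perfect Igusa varieties to Witt vectors, an idea of Caraiani and Scholze \cite{CS}; see also Howe \cite{Ho}.

Second, we prove a density theorem in products of Igusa schemes that holds in every Newton stratum (Theorem \ref{thm:density}). In the supersingular case it follows from Cornut and Vatsal \cite{CV}. In the other cases we observe, as they do, that large torus orbits acquire unipotent invariance, and we then use $\ell$-adic monodromy in place of Ratner's theorem. Monodromy has been used for related density problems in \cite{ER,RY}.

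Third, we show that restriction from the whole modular variety to the CM orbit is injective modulo $p$ in small weight (Proposition \ref{prop:inj}). The constant can then be read from the $q$-expansion after all. For classical modular forms with $\kappa=0$, this is the familiar fact that a form vanishing at all supersingular points is divisible by the Hasse invariant \cite{Se}.

\subsection*{Structure of the article}
We fix notation in \S1. The toric periods and the local Fourier coefficients are computed in \S2 and interpreted geometrically in \S3. The density theorem is proved in \S4, Theorem \ref{thm:A} in \S5, and Theorem \ref{thm:B} in \S6.

\section{Notations}

Let $d=[F:\Q]$, let $\dd$ be the different of $F$, and let $D_F$ be its discriminant. We identify $\Sigma$ with the set of real places of $F$. Fix an isomorphism $\C\cong\C_p$, with valuation $v_p$, maximal ideal $\fm$ and residue field $\FF=\bar\FF_p$. For a finite place $v$ of $F$ we write $\oo_v$, $\varpi_v$ and $q_v$ as usual, and $K_v=K\otimes F_v$. Haar measures give volume one to $\oo_v$ and to $\oo_v^\times$. Let $\psi$ be the character of $\A_F/F$ with $\psi_\infty(x)=e^{2\pi i\Tr x}$. Recall that $\lambda_v$ takes values in $p$-adic units for $v\nmid p$.

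Fix $\theta\in\oo_K$ with $\bar\theta=-\theta$ and $\operatorname{Im}\sigma(\theta)<0$ for all $\sigma\in\Sigma$. The abelian variety $A=\C^\Sigma/\oo_K$ is defined over $\bar\Q$ and has good reduction $\bar A$ over $\FF$. We choose $\Omega=(\Omega_\sigma)$ so that the differentials $\omega_\sigma=\Omega_\sigma dz_\sigma$ are defined over $\bar\Q$. Under \ref{p1} and \ref{p2} we also require that $\theta$ is a unit at $p$ and that the $\omega_\sigma$ form a basis of the N\'eron differentials at $p$.

\subsection{The anticyclotomic group}
For $v\neq\fl$ let $T_v^0=\oo_{K,v}^\times$ if $v$ splits in $K$, and $T_v^0=K_v^\times$ otherwise. Let $T^\fl\subset\A_{K,f}^\times$ be the restricted product of these groups, and put
\[
\cG=\A_{K,f}^\times/K^\times\A_{F,f}^\times T^\fl .
\]
This group is compact, and the map $K_\fl^\times/F_\fl^\times\to\cG$ has discrete kernel and open image. Hence its torsion subgroup $\Delta$ is finite, and $\cG/\Delta=\Gamma$.

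\begin{lem}\label{lem:irrational}
If an idele $t$ represents a nontrivial element of $\Delta$, then $t_\fl\notin K^\times F_\fl^\times$.
\end{lem}
\begin{proof}
Otherwise we may assume $t_\fl=1$. Write $t^m\in\alpha\,\A_{F,f}^\times T^\fl$ with $m\geq1$ and $\alpha\in K^\times$. The component at $\fl$ shows that $\alpha\in F^\times$. Since each $K_v^\times/F_v^\times T^0_v$ is torsion-free, we get $t\in\A_{F,f}^\times T^\fl$.
\end{proof}

\subsection{Matrices}
Let $H=\SL_{F_\fl}(K_\fl)$ and $\Lambda=\oo_\fl+\oo_\fl\theta$. We view $K_\fl^\times$ inside $\GL_{F_\fl}(K_\fl)$, and let $S\subset H$ be the group of elements of norm one in $\oo_{K,\fl}^\times$. In the basis $1,\theta$ we put
\[
\uu(y)=\begin{pmatrix}1&0\\-y&1\end{pmatrix},\qquad
\ba(\alpha)=\begin{pmatrix}1&0\\0&\alpha\end{pmatrix},\qquad
\bd(c)=\begin{pmatrix}c&0\\0&c^{-1}\end{pmatrix},
\]
and $U=\uu(F_\fl)$. For $x,y\in F_\fl$ we have
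\begin{equation}\label{eq:conj}
\bd(c)^{-1}(x+y\theta)\,\bd(c)=\begin{pmatrix}x&c^{-2}\theta^2y\\c^2y&x\end{pmatrix}.
\end{equation}
Consequently, if $|c|\geq1$ and $s\in S$, then
\begin{equation}\label{eq:order}
\{z\in K_\fl\mid z\,s\bd(c)\Lambda\subset s\bd(c)\Lambda\}=\oo_\fl+c^{-2}\oo_\fl\theta .
\end{equation}

\subsection{Characters}
Let $r\geq1$ be an integer such that $1+\fl^r\subset\Nr(K_\fl^\times)$. Let $T_n$ be the image of $1+\fl^n\theta$ in $K_\fl^\times/F_\fl^\times$. When $n$ is large in terms of $r$, the following hold:
\begin{itemize}
\item $T_{n-r}$ is a subgroup, and it embeds in $\Gamma$ with open image;
\item $y\mapsto1+y\theta$ induces an isomorphism $\fl^{n-r}/\fl^n\cong T_{n-r}/T_n$;
\item $\lambda_\fl(1+y\theta)=1$ for $y\in\fl^{n-r}$.
\end{itemize}
For $b\in F_\fl^\times$ define $n(b)$ by $b\,\fl^{n(b)}=\dd_\fl^{-1}$. We say that $b$ is large if $n(b)$ is large.

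\begin{defn}\label{def:type}
Let $b$ be large. A character $\nu\in\widehat\Gamma$ has \emph{type} $(b,r)$ if
\[
\nu_\fl(1+y\theta)=\psi_\fl(-by)\qquad\text{for all }y\in\fl^{n(b)-r}.
\]
The \emph{sign} of $b$, and of $\nu$, is $+$ if $b\in\Nr(K_\fl^\times)$ and $-$ otherwise.
\end{defn}

Every large $b$ occurs. For fixed $r$, all but finitely many $\nu$ have a type, and $b$ is then unique modulo $1+\fl^r$. In particular the sign of $\nu$ does not depend on $r$.

\section{Main computations}

\subsection{The choice of Schwartz functions}
For a finite place $w$ of $K$, let $\phi_w=\mathbf 1_{\oo_w}$ if $\lambda_w$ is unramified, and $\phi_w=\lambda_w^{-1}\mathbf 1_{\oo_w^\times}$ otherwise. For $v\neq\fl$ define a Schwartz function on $K_v$ by
\[
\Phi_v(z)=\begin{cases}\prod_{w\mid v}\phi_w(z_w),&v\text{ unramified in }K,\\
\phi_w(z)+\lambda_w(\varpi_w)\phi_w(\varpi_wz),&v\text{ ramified in }K.\end{cases}
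\]
At $\fl$ we use, for $b\in F_\fl^\times$, the function
\[
\Phi_b(z)=\begin{cases}\lambda_\fl(a)^{-1}\psi_\fl(by),&z=a(1+y\theta)\text{ with }a\in\oo_\fl^\times,\ y\in\fl^{n(b)-r},\\0,&\text{otherwise}.\end{cases}
\]
Similar test vectors, adapted to the leading digits of $\nu$, appear in \cite{Hi04,BHTY}. With the action $(g\Phi)(z)=\Phi(g^{-1}z)$ we have
\begin{equation}\label{eq:Phib}
\ba(\alpha)\Phi_b=\Phi_{b/\alpha},\qquad
\uu(y)\Phi_b=\psi_\fl(by)\Phi_b\quad\text{for }y\in\fl^{n(b)-r}.
\end{equation}

To a Schwartz function $\Phi_v$ we attach the function
\[
f_v(z)=\int_{F_v^\times}\Phi_v(az)\lambda_v(a)\,d^\times a\qquad(z\in K_v,\ z\neq0).
\]
For $v\neq\fl$ the function $f_v\lambda_v$ on $K_v^\times$ is invariant under $F_v^\times T^0_v$, and Tate's local integral gives
\begin{equation}\label{eq:tate}
\sum_{z\in K_v^\times/F_v^\times T_v^0}f_v(z)\lambda_v(z)\nu_v(z)=L(0,\lambda_v\nu_v)\qquad(\nu\in\widehat\Gamma).
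\end{equation}
In particular $f_v=L(0,\lambda_v)\lambda_v^{-1}$ when $v\neq\fl$ is non-split.

\subsection{Toric periods}
Given a Schwartz function $\Phi$ on $K_\fl$, let $f=\prod_vf_v$ be attached to $\Phi\otimes\bigotimes_{v\neq\fl}\Phi_v$. For $t\in\A_{K,f}^\times$ put
\[
P(t,\Phi)=\frac{\pi^{\kappa}\,\Gamma(k\Sigma+\kappa)}{\Omega^{k\Sigma+2\kappa}}\;\lambda(t)\sum_{\xi\in K^\times/F^\times}f(t\xi)\,\lambda_\infty(\xi)^{-1}.
\]
Here and below we use Hecke summation: replace $\lambda$ by $\lambda|\cdot|_K^s$ and continue analytically to $s=0$. The function $P(\cdot,\Phi)$ factors through $\cG$, and
\begin{equation}\label{eq:equiv}
P(t,z\Phi)=\lambda_\fl(z)P(tz^{-1},\Phi)\qquad(z\in K_\fl^\times).
\end{equation}
Since $\ba(c^{-2})=c^{-1}\bd(c)$, we get from \eqref{eq:Phib} and \eqref{eq:equiv} that
\begin{equation}\label{eq:move}
P(ts^{-1},\Phi_{bc^2})=\lambda_\fl(sc)^{-1}P(t,s\bd(c)\Phi_b)\qquad(s\in S,\ c\in F_\fl^\times).
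\end{equation}

\begin{prop}\label{prop:period}
Let $b$ be large and $n=n(b)$. If $\nu$ has type $(b,r)$, then
\[
\cL(\lambda\nu)=\sum_{t\in\cG/T_{n-r}}P(t,\Phi_b)\,\nu(t).
\]
\end{prop}
\begin{proof}
By construction $f_\fl\lambda_\fl\nu_\fl$ is the characteristic function of $T_{n-r}$ on $K_\fl^\times/F_\fl^\times$, so the sum is well defined. The group $K^\times/F^\times$ acts freely on $\A_{K,f}^\times/\A_{F,f}^\times T^\fl T_{n-r}$, because $T_{n-r}$ embeds in $\cG$. The sum therefore unfolds to the product of the local sums \eqref{eq:tate}. The Euler factor at $\fl$ is $1$, since $\lambda\nu$ is ramified at each prime above $\fl$.
\end{proof}

\subsection{Fourier coefficients}
Put $\varphi_v(y)=f_v(1+y\theta)$ for $y\in F_v$. For large $|y|$ we have $\varphi_v(y)=\lambda_v(y)^{-1}f_v(\theta)$. Hence the limit
\[
W_v(\gamma)=\lim_{m\to\infty}\int_{\varpi_v^{-m}\oo_v}\varphi_v(y)\psi_v(-\gamma y)\,dy\qquad(\gamma\in F_v^\times)
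\]
stabilizes. For $\Phi=\Phi_b$, the function $W_\fl$ is a power of $\ell$ times the characteristic function of $b(1+\fl^r)$. If $v\nmid2\theta^2\dd\fl$ and $\lambda_v$ is unramified, integrating first in $y$ gives
\begin{equation}\label{eq:unram}
W_v(\gamma)=\mathbf 1_{\oo_v}(\gamma)\sum_{j=0}^{\ord_v\gamma}(\lambda_v(\varpi_v)q_v)^j .
\end{equation}
The next lemma should be compared with \cite[\S6]{Hs}.

\begin{lem}\label{lem:local}
No $W_v$ vanishes identically. For $v\nmid p\fl$, the minimum of $v_p(W_v(\gamma))$ is $\mu_p(\lambda_v)$ if $v$ is non-split and $\lambda_v$ is ramified, and it is $0$ otherwise.
\end{lem}
\begin{proof}
For $x\in F_v$, the function $y\mapsto\varphi_v(y+x)-\varphi_v(y)$ is locally constant, compactly supported and of integral zero. Its Fourier transform is $(\psi_v(\gamma x)-1)W_v(\gamma)$. The function $\varphi_v$ is nonzero and tends to $0$ at infinity, so it is not constant. Thus $W_v\neq0$.

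Let $v\nmid p\fl$. The Fourier transform preserves the minimal valuation of a Schwartz function, and for each $\gamma\neq0$ some $\psi_v(\gamma x)-1$ is a $p$-adic unit. Therefore
\[
\min_\gamma v_p(W_v(\gamma))=\min_{y,y'}v_p(\varphi_v(y)-\varphi_v(y')).
\]

Suppose $v$ is non-split, so that $\varphi_v(y)=L(0,\lambda_v)\lambda_v(1+y\theta)^{-1}$. If $\lambda_v(1+y\theta)\equiv1$ modulo some ideal for all $y$, then taking $y$ large gives $\lambda_v\equiv1$ on $F_v^\times\theta$, hence on $F_v^\times$, and hence on $K_v^\times$. So the minimum is $v_p(L(0,\lambda_v))+\mu_p(\lambda_v)$. This is $0$ when $\lambda_v$ is unramified.

Suppose $v$ is split. If $\lambda_v$ is ramified, then $f_v$ has integral values, $f_v(1,1)=1$, and $f_v$ vanishes at $(0,2)$ or at $(2,0)$. These points have the form $1+y\theta$, so the minimum is $0$. If $\lambda_v$ is unramified and $\chi=\lambda_v(\varpi_v)$, then
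\[
f_v(z_1,z_2)=(1-\chi)^{-1}\chi^{-\min(\ord z_1,\,\ord z_2)} .
\]
All differences of values are integral, and $\varphi_v(y)-\varphi_v(\varpi_vy)$ is a unit for large $y$.
\end{proof}

For $t\in\A_{K,f}^\times$ and totally positive $\beta\in F$, we put
\[
a(\beta,t)=\Nr_{F/\Q}(\beta)^{k-1}\prod_{v<\infty}W_v(\beta/\Nr t_v),
\]
where $W_\fl$ is attached to $\Phi_b$.

\begin{cor}\label{cor:coeff}
Fix any $b\in F_\fl^\times$.
\begin{enumerate}
\item If $\lambda$ is not self-dual, some $a(\beta,t)$ is nonzero.
\item Assume \ref{p1}--\ref{p3}. The minimum of $v_p(a(\beta,t))$, over all $\beta$ and all $t$ that are units at $p$, is $\mu_p(\lambda)$.
\end{enumerate}
\end{cor}
\begin{proof}
We prove (2) first. For $v\mid p$ the number $\lambda_v(\varpi_v)q_v^k$ is a root of unity. So by \eqref{eq:unram}, $q_v^{(k-1)\ord_v\gamma}W_v(\gamma)$ is integral, and it equals $1$ when $\gamma$ is a unit. With Lemma \ref{lem:local} this gives the lower bound.

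Choose $\gamma\in\A_{F,f}^\times$ with $\gamma_\fl=b$, with $\gamma_v=1$ for $v\mid p$ and for almost all $v$, and with every other $\gamma_v$ attaining the minimum in Lemma \ref{lem:local}. By \ref{p3} and Chebotarev's theorem, there are infinitely many inert $\fq$ for which $W_\fq(\varpi_\fq)=1+\lambda(\varpi_\fq)\Nr\fq$ is a unit. Indeed, a character equal to $-1$ on the nontrivial coset of $\ker\epsilon_{K/F}$ equals $\epsilon_{K/F}$. Replacing $\gamma_\fq=1$ by $\varpi_\fq$ for one such $\fq$ if necessary, we may assume $\epsilon_{K/F}(\gamma)=1$. By class field theory $\gamma=\beta/\Nr t$ with $\beta$ totally positive. After multiplying $t$ by an element of $K^\times$, it is a unit at $p$. This proves (2).

The same argument, with ``nonzero'' in place of ``of minimal valuation'', proves (1).
\end{proof}

\section{Hilbert modular forms at CM points}

\subsection{Moduli schemes}
Let $\widehat L=\Lambda\times\prod_{v\neq\fl}\oo_{K,v}$. For $t\in\A_{K,f}^\times$ let
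\[
A_t=\C^\Sigma/(K\cap t^{-1}\widehat L),
\]
with the trivialization $\eta_t=t^{-1}$ of its Tate module by $\widehat L$. We identify $A_t$ with $A$ up to isogeny, and polarize it by the form $\pm n_t\Tr_{K/\Q}(x\bar y/2\theta)$ for a suitable integer $n_t>0$. Under \ref{p1} and \ref{p2} we only use ideles $t$ that are units at $p$. These represent all of $\cG$, and we can then take $n_t$ prime to $p$.

Fix $t$, and a sufficiently divisible ideal $\fn$ prime to $p\fl$. Let $M$ be the moduli scheme over $W(\FF)$ of $d$-dimensional abelian schemes with an $\oo_F$-action, an $\oo_F$-linear polarization of the same degree as that of $A_t$, and a full level $\fn$ structure. It is quasi-projective.

Let $\widetilde M$ classify in addition an isomorphism $\eta$ from $\Lambda$ to the $\fl$-adic Tate module, under which the Weil pairing pulls back to the same pairing as for $A_t$. Then $\widetilde M$ is a pro-\'etale $\SL(\Lambda)$-torsor over an open and closed subscheme of $M$. The group $H$ acts on the right: an element $h$ replaces the abelian scheme by the $\fl$-isogenous one with Tate module $\eta(h\Lambda)$, and replaces $\eta$ by $\eta\circ h$. We write $x_t$ for the point of $\widetilde M$ given by $A_t$. Its translates $x_th$ all have coordinates in one finite extension of $W(\FF)$.

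\subsection{Eisenstein series}
Let $A'$ be a complex abelian variety as above, with a trivialization $\eta$ of its full Tate module by $\widehat L$ and a basis $(\omega'_\sigma)$ of differentials that are eigenvectors for $F$. With $f$ attached to $\Phi_b$, define
\[
E_b(A',\eta,\omega')=\Gamma(k)^d\sum_{\xi\in(H_1(A',\Q)\smallsetminus0)/F^\times}f(\eta^{-1}\xi)\prod_\sigma\omega'_\sigma(\xi)^{-k}.
\]
Let $\ww_\sigma\subset\cH_\sigma$ be the $\sigma$-components of the Hodge bundle and the de Rham bundle. We use the following facts from \cite[Chapters II, III and V]{Ka78}; see also \cite{Hs}.

\begin{enumerate}[label={(E\arabic*)}]
\item\label{E1} $E_b$ is a holomorphic Hilbert modular form of parallel weight $k$, defined over a number field. Its level is prime to $p$ under \ref{p1} and \ref{p2}. There is no exception for $F=\Q$ and $k=2$, because $\Phi_b$ has integral zero.
\item\label{E2} For a form $E$ of weight $k$, the Gauss--Manin connection and the Kodaira--Spencer isomorphism give an algebraic section $\nabla^\kappa E$ of
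\[
\bigotimes_\sigma\ww_\sigma^{k+\kappa_\sigma}\otimes\operatorname{Sym}^{\kappa_\sigma}\cH_\sigma .
\]
We evaluate it at a family of lines in the $\cH_\sigma$ by passing to the quotients by these lines. Its value at the lines $\ww_\sigma$ is $\pm\prod_\sigma k(k+1)\cdots(k+\kappa_\sigma-1)\cdot E$. The operator $\nabla^\kappa$ is $p$-integral if $p$ is prime to $D_F$, to the level and to the polarization.
\item\label{E3} The value of $\nabla^\kappa E$ at the antiholomorphic lines is the Maass--Shimura derivative of $E$. At a CM point these lines are the $K$-stable complements of the $\ww_\sigma$, so they are algebraic.
\end{enumerate}

We write $\nabla^\kappa E_b(x_th)$ for the value at the $K$-stable complements, in the basis $(\omega_\sigma)$. Differentiating the series term by term gives Damerell's formula
\begin{equation}\label{eq:damerell}
P(t,h\Phi_b)=C_t\cdot\nabla^\kappa E_b(x_th)\quad(h\in H),\qquad
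C_t=\pm\lambda(t)\prod_\sigma\Bigl(\frac{|\sigma(\theta)|}{n_t}\Bigr)^{\kappa_\sigma}.
\end{equation}

\begin{lem}\label{lem:qexp}
The points $x_th$, for $h\in H$, lie on one connected component of the complex modular variety at the level of $E_b$, and they are dense in it for the complex topology. At one of its cusps,
\[
E_b=\pm D_F^{-1/2}\,|\Nr t|^{-1}\sum_{\beta\gg0}a(\beta,t)\,q^\beta .
\]
\end{lem}
\begin{proof}
The first assertion is strong approximation for $\SL_2$. For the same reason, the component contains the points with homology $K$, trivialization $\eta=\ba(\Nr t^{-1})$, and periods $\omega'_\sigma(\theta)=2\pi i$ and $\omega'_\sigma(1)=2\pi iz_\sigma$, where $z_\sigma$ is in the upper half plane. The term $\xi=\theta$ vanishes, since $f_\fl(\theta)=0$. We sum the terms $\xi=1+y\theta$, $y\in F$, by Poisson summation, using
\[
\int_{\mathbf R}(z+y)^{-k}e^{-2\pi i\beta y}dy=\frac{(-2\pi i)^k}{\Gamma(k)}\beta^{k-1}e^{2\pi i\beta z}\qquad(\beta>0).
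\]
The integral vanishes for $\beta<0$. The term $\beta=0$ vanishes because $\varphi_\fl$ has integral zero.
\end{proof}

\subsection{Igusa schemes}
Let $\bX$ be the $p$-divisible group of the reduction of $A_t$. Let $\Ig_m\to M_\FF$ classify isomorphisms from $\bX[p^m]$ to the $p^m$-torsion of the universal abelian scheme, compatible with $\oo_F$ and the polarizations. It is affine and of finite type over $M_\FF$. The limit $\Ig_\infty$ classifies isomorphisms of $p$-divisible groups. For $m\leq\infty$ the group $H$ acts on
\[
\widetilde{\Ig}_m=\Ig_m\times_M\widetilde M .
\]
The reduction of $x_t$, with the identity of $\bX$, is a point $\bar x_t\in\widetilde{\Ig}_m(\FF)$. Let $Y_m$ be the Zariski closure of $\bar x_tH$ in $\widetilde{\Ig}_m$, with its reduced structure. Then $Y_\infty=\varprojlim Y_m$.

\begin{prop}\label{prop:regular}
The numbers $P(t,h\Phi_b)$, for $h\in H$, form a bounded subset of a discretely valued subfield of $\C_p$. Suppose $a\in\bar\Q^\times$ and all the numbers $a^{-1}P(t,h\Phi_b)$ are integral. Then for all large $m$ there is a regular function $\mathcal E$ on $Y_m$ such that
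\[
\mathcal E(\bar x_th)=\bigl(a^{-1}P(t,h\Phi_b)\bmod\fm\bigr)^{p^m}\qquad(h\in H).
\]
\end{prop}
\begin{proof}
Let $\mathscr O$ be the ring of integers of a finite extension of $W(\FF)[1/p]$, with uniformizer $\varpi$. We take the extension so large that $A_t$ has good reduction over it, and that $E_b$, $a$, $C_t$, a $K$-eigenbasis of $H^1_{\mathrm{dR}}(A_t)$ containing the $\omega_\sigma$, and the level structure of $A_t$ at $p$ are all defined over it. Let $\widetilde\bX=A_t[p^\infty]$ over $\mathscr O$.

Let $R$ be the perfection of the coordinate ring of a small affine open subset of $Y_\infty$, and put $\mathscr R=W(R)\otimes_{W(\FF)}\mathscr O$. This ring is $\varpi$-adically complete and torsion-free, and $\mathscr R/\varpi=R$. The $p$-divisible group of the universal abelian scheme over $R$ is identified with $\bX_R$. By the Serre--Tate theorem \cite[Theorem 1.2.1]{Ka81}, the constant lift $\widetilde\bX$ determines a lift of the abelian scheme, with its $\oo_F$-action and polarization, over each $\mathscr R/\varpi^j$. Level structures prime to $p$ lift uniquely. Since the open set is small, these lifts map to one affine open subset of the moduli scheme. They therefore define an abelian scheme $\mathscr A$ over $\mathscr R$ with $\mathscr A[p^\infty]=\widetilde\bX_{\mathscr R}$.

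From $\widetilde\bX$, the abelian scheme $\mathscr A$ inherits a level structure at $p$ over $\mathscr R[1/p]$. It also inherits a basis of de Rham cohomology over $\mathscr R[1/p]$, because this cohomology and its Hodge filtration depend only on the $p$-divisible group \cite{Me}. Evaluating $C_t\nabla^\kappa E_b$ on these data gives an element $G\in\mathscr R[1/p]$. A point $\bar x_th$ of $\Spec R$ induces a map $\mathscr R\to\mathscr O$. By the uniqueness of Serre--Tate lifts, $\mathscr A$ specializes to $x_th$. Hence $G$ specializes to $P(t,h\Phi_b)$, by \eqref{eq:damerell}. Since $Y_\infty$ is quasi-compact, the first assertion follows.

The points $\bar x_th$ are dense in the reduced scheme $\Spec R$. So an element of $\mathscr R$ is divisible by $\varpi$ as soon as all its values at these points are. It follows that $a^{-1}G\in\mathscr R$. The reductions of these elements agree on overlaps, since they agree on a dense set, and so define a function on the perfection of $Y_\infty$. A suitable $p$-power of it is a regular function on $Y_\infty$, and therefore comes from some $Y_m$.
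\end{proof}

\section{Density of CM points}

Let $t_1,\dots,t_n\in\A_{K,f}^\times$, and put $\tau_i=t_{i,\fl}^{-1}$. Fix $m<\infty$. Let $M_i$ be the moduli scheme attached to $t_i$. Let $I$ and $\widetilde I$ be the products over $i$ of the corresponding schemes $\Ig_m$ and $\widetilde{\Ig}_m$, and let $x=(\bar x_{t_i})_i\in\widetilde I(\FF)$. The group $H^n$ acts on $\widetilde I$, and we embed $H$ diagonally in $H^n$.

\begin{thm}\label{thm:density}
Assume that the $\tau_i$ are distinct modulo $K^\times F_\fl^\times$. Let $c_j\in F_\fl^\times$ be any sequence with $|c_j|\to\infty$, and put $\Xi_j=xS\bd(c_j)$. Then the Zariski closure of $\bigcup_j\Xi_j$ in $\widetilde I$ contains $xH^n$.
\end{thm}

The proof divides into two cases. Let $A'$ be an abelian variety of dimension $d$ over $\FF$ with an action of $F$. By Tate's theorem, $\End^0_F(A')\otimes_FF_\fl$ is the centralizer in $\End_{F_\fl}(V_\fl A')$ of a high power of Frobenius. So either $\End_F^0(A')$ is commutative of degree two over $F$, or a power of Frobenius lies in $F$. In the second case $A'$ is supersingular, and $\End^0_F(A')$ is a totally definite quaternion algebra split at $\fl$. Thus $\End^0_F(\bar A)$ is either $K$ or such a quaternion algebra.

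\subsection{The supersingular case}
Let $B=\End^0_F(\bar A)$ be a quaternion algebra, so that $B_\fl=\End_{F_\fl}(K_\fl)$. We use the following case of \cite[Corollary 2.10]{CV}. Let $\mathcal K\subset\widehat B^\times$ and $\mathcal S\subset\A_{K,f}^\times$ be compact open subgroups, and let $g\in H$ lie outside a certain finite union of double cosets of $K_\fl^\times$ and $\mathcal K\cap B_\fl^\times$. Then for any $h_1,\dots,h_n\in H$ there is $s\in\mathcal S$ such that
\[
\tau_i\,s\,g=\gamma_i\,\tau_i\,h_i\,k_i\qquad\text{with }\gamma_i\in B^\times,\ k_i\in\mathcal K,\quad i=1,\dots,n.
\]
The hypothesis of \emph{loc.\ cit.}, that no quotient $\tau_i/\tau_{i'}$ with $i\neq i'$ is $\fl$-rational, is our assumption on the $\tau_i$.

By \eqref{eq:order} this applies to $g=\bd(c_j)$ for large $j$. Take $\mathcal K$ and $\mathcal S$ small. The reduced norm of $\gamma_i$ is a unit of $F$ that is adelically close to $1$. By Chevalley's theorem \cite{Che}, it is the square of a unit $\varepsilon_i$ that is again close to $1$. Write $s_\fl=as'$ with $a\in F_\fl^\times$ close to $1$ and $s'\in S$. At $\fl$ we obtain
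\[
\tau_i\,s'\bd(c_j)=\gamma_i'\,\tau_i\,h_i\,k_i',
\]
where $\gamma_i'=\gamma_i/\varepsilon_i$ has reduced norm one and $k_i'\in H$ is close to $1$. The quasi-isogeny $\gamma_i'$ preserves the polarization. It is close to $1$ away from $\fl$, so it also preserves the structures at $\fn$ and at $p^m$. Hence $\bar x_{t_i}s'\bd(c_j)=\bar x_{t_i}h_ik_i'$ for all $i$. Since the $k_i'$ can be made arbitrarily small, the theorem follows in this case.

\subsection{Unipotent invariance}
For the rest of the section we assume $\End_F^0(\bar A)=K$ and $|c_j|\geq1$. Put
\[
Z=\bigcap_{j_0}\ \overline{\bigcup\nolimits_{j\geq j_0}\Xi_j}\ \subset\ \widetilde I,\qquad\cU_0=\SL(\Lambda)^n.
\]
For an open subgroup $\cU\subset\cU_0$, the scheme $\widetilde I/\cU$ is Noetherian, and the projection to it is closed with profinite fibres. So the image of $Z$ in $\widetilde I/\cU$ is the closure of the image of $\bigcup_{j\geq j_0}\Xi_j$, for all large $j_0$. Let $Z_0$ be the image of $Z$ in $I$.

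\begin{lem}\label{lem:unip}
The set $Z$ is stable under the diagonal action of $U$.
\end{lem}
\begin{proof}
Given $y\in F_\fl$, put $s_j=(1+c_j^{-4}y^2\theta^2)^{1/2}-c_j^{-2}y\theta$, which lies in $S$ for large $j$. By \eqref{eq:conj}, $\bd(c_j)^{-1}s_j\bd(c_j)\to\uu(y)$. So for each $\cU$ we have $\Xi_j\uu(y)\subset\Xi_j\,\cU$ for large $j$. Hence the image of $Z\uu(y)$ in every $\widetilde I/\cU$ lies in that of $Z$. As $Z$ is closed, $Z\uu(y)\subset Z$.
\end{proof}

Each $\Xi_j$ has finite image in $I$. By \eqref{eq:order}, the ring of $\oo_F$-linear endomorphisms of each factor of a point of $\Xi_j$ determines $|c_j|$. It follows that $Z_0$ is infinite. Choose an irreducible component $X$ of $Z_0$ of maximal dimension. Every dense open subset of $X$ meets the images of infinitely many $\Xi_j$. In particular
\begin{equation}\label{eq:nonconst}
\text{each projection }X\to M_i\text{ is non-constant.}
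\end{equation}

Let $z\in Z$ lie above the generic point of $X$, and let $D\subset H^n$ be its stabilizer. Then $D\cap\cU_0$ is the monodromy group, that is, the image of the absolute Galois group of $\FF(X)$ acting on the $\fl$-adic Tate modules of the $n$ universal abelian varieties $\mathscr A_i$. Let $\fg\subset\fsl_2(F_\fl)^n$ be its Lie algebra over $\Q_\ell$, and let $\fg_i$ be the $i$-th projection of $\fg$. The geometric monodromy group of a pure lisse sheaf has semisimple identity component \cite[1.3.9 and 3.4.1(iii)]{De}, so $\fg$ is semisimple.

\begin{lem}\label{lem:normalize}
There is a compact set $C\subset H^n$ with $U\subset DC$. Moreover $U$ normalizes $\fg$.
\end{lem}
\begin{proof}
For $u\in U$ the point $zu$ lies in $Z$, and its residue field has transcendence degree $\dim Z_0$. Hence it lies above one of the finitely many generic points of $Z_0$. The fibres of $\widetilde I\to I$ are $\cU_0$-orbits, so $zU$ is contained in finitely many $\cU_0$-orbits. This is the first assertion.

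Since $D\cap\cU_0$ is open in $D$, the group $D$ normalizes $\fg$. It preserves the Killing form, so it acts by $\pm1$ on a generator $w$ of $\bigwedge^{\dim\fg}\fg$. Therefore the map $u\mapsto\Ad(u^{-1})w$ is bounded on $U$. It is a polynomial map on a $\Q_\ell$-vector space, so it is constant.
\end{proof}

\subsection{Monodromy}
We use the theorem of Zarhin and Mori \cite[Chapter XII]{MB}. It implies that for abelian varieties $A',A''$ with $F$-action over a finitely generated field of characteristic $p$,
\begin{equation}\label{eq:zarhin}
\Hom^0_F(A',A'')\otimes_FF_\fl=\Hom_{F_\fl[\Gal]}(V_\fl A',V_\fl A'').
\end{equation}
We apply it after descending $X$ to a finite field.

\begin{lem}\label{lem:nonzero}
Each $\fg_i$ is nonzero.
\end{lem}
\begin{proof}
The points of the $\Xi_j$ lift to the product of the schemes $\Ig_\infty$. So the fibre product of $X$ with this product has dense image in $X$. It is quasi-compact over $X$, and hence its image contains the generic point. Thus $\mathscr A_i[p^\infty]\cong\bX$ over some algebraically closed field $\mathbf K$ containing $\FF(X)$.

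Suppose $\fg_i=0$. On a finite cover of a model of $X$, the representation $V_\fl\mathscr A_i$ is then pulled back from the finite field. So it is isomorphic to the Tate module of the fibre $A'$ at a rational point. By \eqref{eq:zarhin} there is an isogeny $A'_{\mathbf K}\to\mathscr A_{i,\mathbf K}$. The prime-to-$p$ part of its kernel is defined over $\FF$. The $p$-part is the kernel of a homomorphism $A'[p^\infty]_{\mathbf K}\to\bX_{\mathbf K}$. Homomorphisms of $p$-divisible groups do not change under an extension of algebraically closed fields, so this part is also defined over $\FF$. Hence $\mathscr A_{i,\mathbf K}$ is defined over $\FF$, and so are its endomorphisms, polarization and level structure. This contradicts \eqref{eq:nonconst}.
\end{proof}

\begin{lem}\label{lem:noisogeny}
For $i\neq i'$ there is no $F$-linear isogeny $\mathscr A_i\to\mathscr A_{i'}$ over a finite extension of $\FF(X)$.
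\end{lem}
\begin{proof}
Such an isogeny specializes, at points of $\Xi_j$ for infinitely many $j$, to $F$-linear isogenies of one fixed degree. All the abelian varieties involved are identified with $\bar A$ up to isogeny, so these are elements $\beta_j\in K^\times$. Since $H$ preserves volumes, $\Nr_{K/\Q}(\beta_j)$ is independent of $j$. Away from $\fl$ the $\beta_j$ lie in the fixed lattice $\Hom_{\oo_F}(\bar A_{t_i},\bar A_{t_{i'}})$. At $\fl$, by \eqref{eq:order},
\[
\beta_j\,\tau_i/\tau_{i'}\in\oo_\fl+c_j^{-2}\oo_\fl\theta .
\]
Thus the $\beta_j$ lie in a fixed fractional ideal and have a fixed norm. As $\oo_F^\times$ has finite index in $\oo_K^\times$, they fall into finitely many classes modulo $\oo_F^\times$. So a single $\beta\in K^\times$ satisfies the displayed relation for infinitely many $j$. Then $\beta\tau_i/\tau_{i'}\in F_\fl^\times$, contrary to our assumption.
\end{proof}

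\begin{prop}\label{prop:big}
We have $\fg=\fsl_2(F_\fl)^n$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:nonzero}, the $F_\fl$-span of $\fg_i$ is a nonzero perfect subalgebra of $\fsl_2(F_\fl)$, so it is everything. Hence $\fg$ has trivial centralizer in $\fsl_2(F_\fl)^n$. By Lemma \ref{lem:normalize}, the Lie algebra $\fu$ of the diagonal group $U$ acts on $\fg$ by derivations, and these are inner. Therefore $\fu\subset\fg$.

Now $\fg_i$ contains the nilpotent line $\operatorname{Lie}U$ and an element outside the Borel subalgebra that normalizes this line. Taking brackets twice gives $\fg_i=\fsl_2(F_\fl)$, which is simple over $\Q_\ell$.

Suppose $\fg\neq\fsl_2(F_\fl)^n$. A subalgebra of a product of simple Lie algebras that surjects onto each pair of factors is the whole product; see \cite{Ri}. So by Goursat's lemma, the projection of $\fg$ to some pair $(i,i')$ is the graph of a $\Q_\ell$-automorphism of $\fsl_2(F_\fl)$. Such an automorphism is semilinear over $F_\fl$. It is the identity on $\operatorname{Lie}U$, so it is linear, and it is conjugation by an element of $\GL_2(F_\fl)$.

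On a finite cover of a model of $X$, the representations $V_\fl\mathscr A_i$ and $V_\fl\mathscr A_{i'}$ of the geometric Galois group are therefore isomorphic and absolutely irreducible. The arithmetic Galois group acts on the line of intertwining maps by a character. Its square is trivial, since both determinants are cyclotomic. After a further quadratic extension, \eqref{eq:zarhin} gives an $F$-linear isogeny. This contradicts Lemma \ref{lem:noisogeny}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:density}]
By Proposition \ref{prop:big}, $D$ is open in $H^n$. By Lemma \ref{lem:normalize}, its projection to each factor is unbounded. A proper open subgroup of $\SL_2(F_\fl)$ is compact \cite{Pr}, so each projection is onto. The intersection of $D$ with each factor is then open and normal in $H$, and hence equals $H$. Thus $D=H^n$.

The closure of $z$ is therefore an $H^n$-stable subset of $Z$. It maps onto $X$, so it contains the whole preimage of $X$. That preimage meets some $\Xi_j\subset xH^n$. Hence $Z\supset xH^n$.
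\end{proof}

\section{Stability of the valuations}

Fix $r$, and for $b\in F_\fl^\times$ define
\begin{equation}\label{eq:mu}
\mu(b)=\inf\{v_p(P(t,h\Phi_b))\mid t\in\cG,\ h\in H\}.
\end{equation}

\begin{lem}\label{lem:mu}
The infimum is attained in $\Q\cup\{\infty\}$ and depends only on the sign of $b$. It is finite if $\lambda$ is not self-dual.
\end{lem}
\begin{proof}
The image of $S$ has finite index in $\cG$. So by \eqref{eq:equiv} finitely many $t$ suffice, and the infimum is attained by Proposition \ref{prop:regular}. If $\alpha$ is a norm from $K_\fl^\times$, then $\ba(\alpha)\in K_\fl^\times H$. So $\mu(b/\alpha)=\mu(b)$ by \eqref{eq:Phib} and \eqref{eq:equiv}.

Suppose $\mu(b)=\infty$. By \eqref{eq:damerell} and the density in Lemma \ref{lem:qexp}, the Maass--Shimura derivative of $E_b$ vanishes on the component of every $x_t$. This derivative is injective on holomorphic forms of weight $k\geq1$, so all $a(\beta,t)$ vanish. By Corollary \ref{cor:coeff}, $\lambda$ is self-dual.
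\end{proof}

We write $\mu^\pm$ for the value of $\mu(b)$ when $b$ has sign $\pm$.

\begin{prop}\label{prop:key}
Let $b$ be sufficiently large, of sign $\pm$. Then every $\nu$ of type $(b,r)$ satisfies $v_p(\cL(\lambda\nu))\geq\mu^\pm$, and at least one of them gives equality.
\end{prop}
\begin{proof}
The inequality follows from Proposition \ref{prop:period}. So we may assume that $\mu=\mu^\pm$ is finite. Suppose equality fails for all characters of type $(b_j,r)$, where $|b_j|\to\infty$. Since $F_\fl^\times$ has finitely many square classes, we may assume $b_j=b_0c_j^2$.

The characters of type $(b_j,r)$ form a coset of the dual of the finite $\ell$-group $\Gamma/T_{n(b_j)-r}$. Since $\ell\neq p$, Fourier inversion in Proposition \ref{prop:period} gives
\[
v_p\Bigl(\sum_{\delta\in\Delta}P(\delta t,\Phi_{b_j})\Bigr)>\mu\qquad\text{for all }t\in\cG .
\]
Choose $t_0$ and $h_0$ such that $a=P(t_0,h_0\Phi_{b_0})$ has valuation $\mu$, and define
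\[
F_\delta(h)=a^{-1}P(\delta t_0,h\Phi_{b_0})\bmod\fm\qquad(\delta\in\Delta,\ h\in H).
\]
By \eqref{eq:move}, we have $\sum_\delta F_\delta(s\bd(c_j))=0$ for all $s\in S$ and all $j$.

By Proposition \ref{prop:regular}, for large $m$ each $F_\delta^{p^m}$ is given by a regular function on the closure of $\bar x_{\delta t_0}H$. By Lemma \ref{lem:irrational}, the ideles $\delta t_0$ satisfy the hypothesis of Theorem \ref{thm:density}. We conclude that
\[
\sum_\delta F_\delta(h_\delta)=0\qquad\text{for all }(h_\delta)\in H^\Delta .
\]
Hence $F_1$ is constant. But $F_1(h_0)=1$, while $F_1(h_0\uu(y))=\psi_\fl(b_0y)$ for $y\in\fl^{n(b_0)-r}$ by \eqref{eq:Phib}. For suitable $y$ this is a nontrivial $\ell$-power root of unity, which is not $1$ modulo $\fm$. This is a contradiction.
\end{proof}

The proposition shows that $\mu^\pm$ is the lower limit of $v_p(\cL(\lambda\nu))$ over the characters of sign $\pm$. In particular it is independent of $r$.

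\begin{lem}\label{lem:galois}
There is $r_0$ such that, for all but finitely many $\nu$,
\[
v_p(\cL(\lambda\nu^j))=v_p(\cL(\lambda\nu))\qquad\text{for all }j\in1+\ell^{r_0}\Z_\ell .
\]
\end{lem}
\begin{proof}
Choose representatives $t$ for the finite group $\cG/S$, and representatives $b_0$ for the square classes of $F_\fl^\times$. Let $K'$ be a number field over which the following are defined: the varieties $A$ and $A_t$ with their $K$-actions and identifications, the $\omega_\sigma$, the forms $E_{b_0}$, the constants $C_t$, and the values of $\lambda_\fl$. An element $\rho\in\Gal(\bar\Q/K')$ acts on the adelic Tate module of $A$ by some $z_\rho\in\widehat\oo_K^\times$. After enlarging $K'$ we have $\lambda(z_\rho)=1$ for all $\rho$.

Conjugation by $\rho$ replaces the trivialization $t^{-1}h$ by $z_\rho t^{-1}h$. So \eqref{eq:damerell} gives $P(t,h\Phi_{b_0})^\rho=P(tz_\rho^{-1},h\Phi_{b_0})$. By \eqref{eq:move} it follows that $P(t,\Phi_b)^\rho=P(tz_\rho^{-1},\Phi_b)$ for all $t\in\cG$ and all $b$.

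Suppose $\rho$ acts on the $\ell$-power roots of unity by $j\equiv1\bmod\ell^r$. Then $\nu^j$ has the same type as $\nu$, and Proposition \ref{prop:period} gives
\[
\cL(\lambda\nu)^\rho=\nu^j(z_\rho)\,\cL(\lambda\nu^j).
\]
We let $\rho$ run through the decomposition group at $\fm$. This group preserves $v_p$ and has open image in $\Z_\ell^\times$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Part (1) and the finiteness follow from Proposition \ref{prop:key} and Lemma \ref{lem:mu}.

For (3), take $r\geq r_0$, and let $\nu$ have type $(b,r)$ with $n=n(b)$ large. Since $\Gamma\cong\Z_\ell$, the kernel of $\nu$ is $T_n$, and $\nu^{\ell^r}$ generates the dual of $\Gamma/T_{n-r}$. So the characters of type $(b,r)$ are exactly the $\nu^j$ with $j\equiv1\bmod\ell^r$. By Lemma \ref{lem:galois} they all give the same valuation, and by Proposition \ref{prop:key} it is $\mu^\pm$.

For (2), suppose that the characters of sign $\pm$ giving equality are not Zariski dense. The closure of a set of torsion points of a torus is a finite union of torsion cosets \cite{La}. So there are finitely many nontrivial $\gamma_i\in\Gamma$ such that each of these characters kills some $\gamma_i$. For large $j$ write $\gamma_i^{\ell^{2j}}=1+y_{ij}\theta$. Then $\ell^{-2j}y_{ij}$ converges to a nonzero element $y_i\in F_\fl$, namely the logarithm of $\gamma_i$.

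Choose $b_0$ of sign $\pm$ with $\Tr_{F_\fl/\Q_\ell}(b_0y_i)\neq0$ for all $i$. After dividing $b_0$ by an even power of $\ell$, we have $\psi_\fl(b_0y_i)\neq1$ for all $i$. Choose $r$ so that all $b_0y_i$ lie in $\fl^{-r}\dd_\fl^{-1}$. For large $j$, every $\nu$ of type $(\ell^{-2j}b_0,r)$ satisfies
\[
\nu(\gamma_i)^{\ell^{2j}}=\psi_\fl(-b_0y_i)\neq1\qquad\text{for all }i.
\]
By Proposition \ref{prop:key} one such $\nu$ gives equality. This is a contradiction.
\end{proof}

\section{Primitivity at non-ordinary primes}

We now assume \ref{p1} and \ref{p2}. Then the moduli scheme at the level of $E_b$ is smooth, each connected component has irreducible geometric fibres, and the $q$-expansion principle holds on each component \cite{Ra}. Let $\cC$ be the special fibre of the component containing $x_t$. When $d=1$ we add the cusps to $\cC$.

\subsection{The stratification}
Each $\sigma\in\Sigma$ corresponds to a prime $\fp_\sigma\mid p$ of $F$, and there is a partial Hasse invariant $h_\sigma\in H^0(\cC,\ww_\sigma^{p-1})$. For $J\subset\Sigma$, let $\cC_J$ be the common zero scheme of the $h_\sigma$ with $\sigma\in J$. We recall the following from \cite{GO}.
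\begin{itemize}
\item $\cC_J$ is smooth of pure codimension $|J|$, and it is proper if $J\neq\emptyset$.
\item $\ww_\sigma$ is a torsion line bundle on $\cC_J$ for $\sigma\in J$.
\item $\cC_\Sigma$ is the supersingular locus.
\end{itemize}
The bundle $\bigotimes_\sigma\ww_\sigma$ is ample. This has the following consequence, which we use as in Chai's work on Hecke orbits \cite{Ch}.

\begin{lem}\label{lem:finite}
Let $Z\subset\cC$ be closed, and let $J\neq\emptyset$ be maximal such that $Z\cap\cC_J\neq\emptyset$. Then $Z\cap\cC_J$ is finite. Every component of every $\cC_J$ meets $\cC_\Sigma$.
\end{lem}
\begin{proof}
On the proper scheme $Z\cap\cC_J$, the $h_\sigma$ with $\sigma\notin J$ vanish nowhere. So all the $\ww_\sigma$ are torsion there, and ampleness gives finiteness. For the last assertion take $Z$ to be the component and compare dimensions. This also applies to $\cC$ itself, since the reduction of $x_t$ is non-ordinary by \ref{p1}.
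\end{proof}

The next argument, by repeated division by partial Hasse invariants, is of the kind used in \cite{DK}.

\begin{lem}\label{lem:ss}
A section of $\bigotimes_\sigma\ww_\sigma^k$ on $\cC$, with $k\leq p-2$, that vanishes on $\cC_\Sigma$ is zero.
\end{lem}
\begin{proof}
We first claim that $\bigotimes\ww_\sigma^{k_\sigma}$ has no nonzero section on $\cC_J$ if $k_\sigma<0$ for some $\sigma\notin J$. We use descending induction on $J$. If $J\cup\{\sigma\}=\Sigma$, then $\cC_J$ is a proper curve on which $\ww_\sigma$ is ample and the other factors are torsion, so the claim holds. Otherwise pick $\sigma'\notin J\cup\{\sigma\}$. By induction any section vanishes on $\cC_{J\cup\{\sigma'\}}$, so it is divisible by $h_{\sigma'}$. The quotient still has negative weight at $\sigma$. Hence the section is divisible by all powers of $h_{\sigma'}$. By Lemma \ref{lem:finite}, $h_{\sigma'}$ has a zero on each component of $\cC_J$, so the section is zero.

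Now suppose that the given section vanishes on $\cC_{J\cup\{\sigma\}}$, where $\sigma\notin J$. Its quotient by $h_\sigma$ on $\cC_J$ has weight $k-(p-1)<0$ at $\sigma$. By the claim, the section vanishes on $\cC_J$. We descend in this way to $J=\emptyset$.
\end{proof}

\subsection{Restriction to the CM orbit}

\begin{lem}\label{lem:orbit}
The closure of $\bar x_tH$ in $\widetilde M_\FF$ contains every point above $\cC_\Sigma$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:finite} to the image of this closure in $\cC$. Since $H$ preserves the strata, we find a point $y$ of the closure such that $yH$ has finite image in $\cC$. If $B=\End^0_F(A_y)$ were commutative, the lattices $h\Lambda$ would have infinitely many different stabilizers in $B_\fl$, and the image would be infinite. So $B$ is a quaternion algebra and $y$ is supersingular.

It remains to show that any $y'\in\widetilde M(\FF)$ above $\cC_\Sigma$ lies in $yH$. By the Skolem--Noether theorem there is an $F$-linear quasi-isogeny $A_y\to A_{y'}$. It matches the polarizations up to a totally positive element of $F$. That element is a reduced norm from $B$, so we may assume that the polarizations match exactly. At each $\fp_\sigma$ we then have a quasi-isogeny of height zero between one-dimensional formal groups, which is an isomorphism.

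Since $y$ and $y'$ lie over the same component, their Tate modules away from $p\fl$ are isomorphic, compatibly with the pairings and level structures. By strong approximation for the norm one group $B^1$, which is non-compact at $\fl$, we can modify the quasi-isogeny so that it induces such an isomorphism. At $\fl$ the two trivializations then differ by an element of $H$.
\end{proof}

\begin{prop}\label{prop:inj}
Let $E\neq0$ be a modular form of weight $k$ on $\cC$. Then $\nabla^\kappa E(\bar x_th)\neq0$ for some $h\in H$.
\end{prop}
\begin{proof}
Let $\mathcal P\to\widetilde M_\FF$ be the product of the bundles of lines in the $\cH_\sigma$. It carries an action of $H$. By \ref{E2}, $\nabla^\kappa E$ is a section of a line bundle on $\mathcal P$, of degree $\kappa_\sigma$ on the $\sigma$-th factor of each fibre. Since $p$ is unramified in $K$, the $K$-stable complements define a point of $\mathcal P$ above $\bar x_t$. Suppose that $\nabla^\kappa E$ vanishes on the $H$-orbit of this point, and hence on the closure $\mathcal B$ of the orbit.

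Let $y\in\widetilde M(\FF)$ lie above $\cC_\Sigma$. The map $\mathcal P\to\widetilde M_\FF$ is proper, so the fibre $\mathcal B_y$ is non-empty by Lemma \ref{lem:orbit}. It is stable under the stabilizer of $y$ in $H$. This stabilizer is an $\fl$-arithmetic congruence subgroup of $B^1$, where $B=\End^0_F(A_y)$. By strong approximation it is dense in $\prod_\sigma B^1_{\fp_\sigma}$. So $\mathcal B_y$ is stable under the action of this product on $\prod_\sigma\mathbf P(\cH_{\sigma,y})$.

Let $\Pi\in B_{\fp_\sigma}$ satisfy $\Pi^2=p$. The element $(1+\Pi)(1-p)^{-1/2}$ has norm one. It acts on $\cH_{\sigma,y}$, which is the Dieudonn\'e module modulo $p$, as a nontrivial unipotent map fixing the line $\ww_\sigma$. Every other line therefore has at least $p>\kappa_\sigma$ translates. A section of degree $\kappa_\sigma$ that vanishes on all of them vanishes identically, and in particular at $\ww_\sigma$.

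Applying this in one factor at a time, we see that $\nabla^\kappa E$ vanishes at the point $(\ww_\sigma)_\sigma$ above $y$. By \ref{E2} and the inequalities $k+\kappa_\sigma\leq p$, this means $E(y)=0$. So $E$ vanishes on $\cC_\Sigma$, contrary to Lemma \ref{lem:ss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $b$ be arbitrary, and let $t$ be a unit at $p$. We claim that
\[
\min_{h\in H}v_p(P(t,h\Phi_b))=\min_{\beta\gg0}v_p(a(\beta,t)).
\]
This is clear if all the $a(\beta,t)$ vanish. Otherwise let $a$ be one of minimal valuation. By Lemma \ref{lem:qexp} and the $q$-expansion principle, $a^{-1}E_b$ is integral on the component of $x_t$ and has nonzero reduction on $\cC$. The values of $a^{-1}\nabla^\kappa E_b$ at the points $x_th$ are therefore integral. By Proposition \ref{prop:inj} one of them is a unit. Since $C_t$ is a unit, the claim follows from \eqref{eq:damerell}.

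Taking the minimum over $t$, and using \eqref{eq:mu} and Corollary \ref{cor:coeff}, we obtain $\mu(b)=\mu_p(\lambda)$. The last assertion of the theorem follows from Theorem \ref{thm:A}(3).
\end{proof}

\begin{rem}
Some bound on the weight is needed in Theorem \ref{thm:B}. Let $F=\Q$ and $\kappa=0$, let $p\geq5$ be inert in $K$, and let $\lambda$ be unramified at $p$. For $k\geq3$, the values $P(t,h\Phi_b)$ are integral combinations of values of $\wp^{(k-2)}$ at nonzero torsion points of order prime to $p$. The $p$-th power of the invariant derivation vanishes on a supersingular elliptic curve. Hence $\mu^\pm>0$ whenever $k\geq p+2$, even if $\mu_p(\lambda)=0$.
\end{rem}

\end{document}
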